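\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}\newcommand{\fw}{\mathfrak w}
\newcommand{\op}{\operatorname}
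\newcommand{\Sing}{\op{Sing}}\newcommand{\Bs}{\op{Bs}}\newcommand{\ev}{\op{ev}}
\newcommand{\pr}{\op{pr}}\newcommand{\gr}{\op{gr}}\newcommand{\DR}{\op{DR}}
\newcommand{\ch}{\op{ch}}\newcommand{\IC}{\op{IC}}\newcommand{\Supp}{\op{Supp}}
\newcommand{\Hom}{\op{Hom}}\newcommand{\Ext}{\op{Ext}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}{Convention}

\begin{document}

\title[The Andreotti--Mayer locus]{The Andreotti--Mayer locus in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, for every $g\ge6$, the complex principally polarized abelian varieties of dimension $g$ whose theta divisor has a singular locus of dimension at least $g-4$. Each of them is a Jacobian or a product, or is a limit of Prym varieties of bielliptic curves, or contains an abelian subvariety of dimension between $2$ and $g-2$ on which the polarization has degree two. Thus the list of components of the Andreotti--Mayer locus found by Debarre in 1988 is complete. No assumption is made on endomorphisms or on the type of the singularities.
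\end{abstract}

\maketitle

\section*{Introduction}
Many loci in the moduli space $\cA_g$ of complex principally polarized abelian varieties (ppav) are defined by asking the theta divisor to be very singular. A computation near a degenerate ppav often shows that a given geometric family is an irreducible component of such a locus. Grushevsky and Salvati Manni \cite{GSM} do this for the Hessian rank loci and the vanishing gradient locus, by expanding near products of elliptic curves. The model for these results is the theorem of Andreotti and Mayer \cite{AM}. If
$$\cN_k:=\{(A,\Theta)\in\cA_g:\dim\Sing\Theta\ge k\},$$
then the closure $\cJ_g$ of the locus of Jacobians is an irreducible component of $\cN_{g-4}$. A local computation cannot tell what the other components are. In this paper we find all of them.

Let $\cR_g$ be the locus of decomposable ppav. The \emph{degree} of an abelian subvariety $B$ of a polarized abelian variety $(X,L)$ is $\deg B:=\chi(L|_B)$. Let $\cA^2_{t,g-t}$ be the locus of ppav containing an abelian subvariety of dimension $t$ and degree two. If $C\to E$ is a double cover of an elliptic curve by a smooth curve of genus $h+1$, the kernel of $JC\to E$ has dimension $h$ and degree two. Let $\cB_h$ be the closure of the locus of these kernels in the moduli space of abelian varieties of type $(1,\dots,1,2)$. Let $\cE_{g,0}$ be the locus of ppav that have a double cover in $\cB_g$, and $\cE_{g,1}$ the locus of ppav that contain a member of $\cB_{g-1}$. These two loci are closures of families of Prym varieties of bielliptic curves.

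Beauville \cite{Bea} determined $\cN_{g-4}$ for $g=4$. Debarre \cite{Deb88} showed that for $g\ge5$ the loci $\cE_{g,0}$, $\cE_{g,1}$, and $\cA^2_{t,g-t}$ with $2\le t\le g/2$, are components of $\cN_{g-4}$. He and Donagi \cite{Don} proved that in genus five, where every ppav is a generalized Prym variety, no further components occur besides Jacobians and products. The case $g\ge6$ was left open; see \cite[\S5]{Gru} and \cite{Pod}. For larger singular loci, Ein and Lazarsfeld \cite{EL} proved that $\cN_{g-2}=\cR_g$. Very recently Meng and Popa \cite{MeP} and Huang and Jiang \cite{HJ}, using work of Chen \cite{Che}, proved that $\cN_{g-3}\setminus\cR_g$ consists of hyperelliptic Jacobians. Our main result is the following.

\begin{thm}\label{thm:main}
For every $g\ge5$,
$$\cN_{g-4}=\cJ_g\cup\cR_g\cup\cE_{g,0}\cup\cE_{g,1}\cup\bigcup_{2\le t\le g/2}\cA^2_{t,g-t}\,.$$
\end{thm}

\begin{rem}
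For $g=5$ this is the theorem of Debarre and Donagi, and our proof covers $g\ge6$. The loci on the right other than $\cJ_g$ lie in the theta-null divisor, so the theorem contains Beauville's conjecture that $\cN_{g-4}\setminus\cJ_g$ does as well. All of them except $\cJ_g$ and $\cE_{g,0}$ consist of non-simple abelian varieties, and most of our work goes into controlling abelian subvarieties.
\end{rem}

One step in that control is a statement on arbitrary polarizations. Earlier results on base loci are in \cite{Par,HJ,MeP}.

\begin{thm}\label{thm:base}
Let $(X,L)$ be a polarized abelian variety with no non-zero abelian subvariety of degree one. Suppose that the base locus of $|L|$ has a component of codimension two, or that all members of $|L|$ are singular along a common subvariety of codimension four. Then $X$ contains an abelian subvariety of degree two and dimension at least two.
\end{thm}

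Our method starts from an idea of \cite{MeP,HJ}. Since all sections of $2\Theta$ are even, an ideal $I$ for which no twist of $I(2\Theta)$ has higher cohomology has a large theta-dual in the sense of \cite{PP}. For the ideal of a singular locus of dimension $g-4$ this vanishing fails, already on Jacobians. We measure the failure by an obstruction class. Hodge theory shows that the class is supported at finitely many points, unless the singular locus has a component that is a product, and we control such components by intersection theory. A Chern character computation, refining the one in \cite{MeP,HJ}, then produces a surface of translates of $\Theta$ containing the singular locus. In the main case this surface lies in the base locus of the linear system $\Gamma_{00}$, and we conclude by the proof of the $\Gamma_{00}$ conjecture due to Grushevsky and Shatsila \cite{GS}.

\smallskip
Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:formula} we study the obstruction class, for any polarization. In Section~\ref{sec:base} we prove Theorem~\ref{thm:base}. In Section~\ref{sec:sing} we verify the hypotheses of Section~\ref{sec:formula} for singular loci of theta divisors, and in Section~\ref{sec:end} we prove Theorem~\ref{thm:main}.

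\section{Notation: abelian subvarieties and Hodge modules}\label{sec:notation}
Let $X$ be an abelian variety of dimension $N$, with a symmetric ample line bundle $L$. We use $\ell:=c_1(L)$ as a Hermitian metric on $T_0X$, and identify $T_0X$ with the other tangent spaces and with $H^1(\cO_X)$. We set
$$L_a:=t_a^*L,\qquad M_s:=L\otimes L_{-s},\qquad \cP_s:=M_s\otimes L^{-2},$$
and let $\CC_s$ be the unitary local system of $\cP_s$. The \emph{theta-dual} of $Y\subset X$ is
$$\TT(Y):=\{a\in X: Y+a\subset\Bs|L|\}.$$
The group $K(L)$, of order $\chi(L)^2$, acts irreducibly on $|L|$. So if one member contains a $K(L)$-invariant set, or is singular along it, then all members are. If $|L|$ has a base divisor, then $X$ has a non-zero abelian subvariety of degree one \cite[\S4.3]{BL}.

For an abelian subvariety $B$ we denote by $B^\perp$ its complement, and by $\pi_B:X\to X/B$ the projection. We have
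\begin{equation}\label{eq:compl}
\deg B\cdot\deg B^\perp=\chi(L)\,|B\cap B^\perp|,\qquad K(L|_B)=B\cap(K(L)+B^\perp).
\end{equation}
If $L=\cO(\Theta)$ is principal, with section $\theta$, then $\deg B=\deg B^\perp$ and
\begin{equation}\label{eq:theta}
\theta(w+y)=\sum s_i(w)\,t_i(y)\qquad(w\in B,\ y\in B^\perp)
\end{equation}
for bases $s_i$ of $H^0(L|_B)$ and $t_i$ of $H^0(L|_{B^\perp})$. Thus $\Theta$ contains $w+B^\perp$ exactly when all $s_i$ vanish at $w$, and is singular along it exactly when they all vanish doubly.

The \emph{stabilizer} of a subvariety is the identity component of the group of translations preserving it. If $Y,Y'$ are irreducible and $B$ is the stabilizer of $Y+Y'$, then \cite[Ch.~VIII, Th.~2.2]{Deb99}
\begin{equation}\label{eq:sum}
\dim\pi_B(Y+Y')=\dim\pi_B(Y)+\dim\pi_B(Y').
\end{equation}
We regard cohomology classes as invariant forms. The class of a subvariety of codimension $k$ vanishes on a $k$-plane $U\subset T_0X$ if and only if $U$ meets all its tangent spaces non-trivially. A \emph{torsion coset} is a set $\alpha+B$ with $\alpha$ torsion. A point is \emph{generic} in it if it lies in no smaller torsion coset.

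\smallskip
We use mixed Hodge modules \cite{Sai90} of geometric origin, with $\gr^p_F\DR:=\gr^F_{-p}\DR$. Besides strictness and the decomposition theorem we need three facts.
\begin{itemize}
\item[(H1)] The lowest piece of the Hodge filtration is annihilated by the ideal of the reduced support.
\item[(H2)] Let $Q$ be pure, with strict support $Y$ and lowest piece $\cF$, and let $\pi$ be proper. Then $R^i\pi_*\cF$ is torsion free on $\pi(Y)$, and comes from the summand of $\cH^i\pi_*Q$ with strict support $\pi(Y)$ \cite{Sai91}.
\item[(H3)] The set of $s$ with $\gr^p_FH^j(X,Q\otimes\CC_s)\ne0$ is a finite union of torsion cosets. Let $s$ be generic in $\alpha+B$, let $\pi=\pi_{B^\perp}$, and write $\CC_s=\CC_\alpha\otimes\pi^*\CC'$. Then by generic vanishing $H^j(Q\otimes\CC_s)=H^0(\cH^j\pi_*(Q\otimes\CC_\alpha)\otimes\CC')$ \cite{PS,Schn}.
\end{itemize}

\section{The obstruction class}\label{sec:formula}
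In this section $Z\subset X$ is a non-empty reduced closed subscheme of dimension $n\le N-2$, with ideal $I$. An $n$-dimensional component $S$ of $Z$ is \emph{stable} if $S+K(L)\subset Z$. For principal $L$ this is no condition.

\subsection{A reproducing formula}
Fix a point $p$ of a stable component. Let $m$ be the addition map, and let $\cM$ be the pullback of $m^*L\otimes\pr_1^*L^{-1}\otimes\pr_2^*L^{-1}$ under $(z,q)\mapsto(z-p,z-q)$. It restricts to $M_{p+q}$ on $X\times\{q\}$. It is trivial along $z=q$, and along $z=p+k$ for $k\in K(L)$. So the vector bundle $\cV:=\pr_{2*}\cM$ carries linear forms $\ev_q$ and $\ev_{p+k}$. Since $R\pr_{1*}\cM\cong\cO_{p+K(L)}[-N]$, Serre duality shows that the $\ev_{p+k}$ are a basis of $\Hom(\cV,\cO_X)$. Hence there are constants $c_k$ such that
$$\ev:=\ev_q-\sum c_k\ev_{p+k}$$
vanishes on $\cV$. For principal $L$ this is the evenness of sections of $2\Theta$.

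Now restrict $q$ to $Z$, and let $\cU:=R\pr_{2*}(\pr_1^*I\otimes\cM)$. This is a perfect complex on $Z$ with fibers $R\Gamma(I\otimes M_{p+q})$. The cone of $\cU\to\cV$ is $R\pr_{2*}(\cM|_{Z\times Z})$. The form $\ev$ is defined on this cone and vanishes on $\cV$, so it factors through a map
$$\xi_p:\cU[1]\longrightarrow\cO_Z\,.$$
We write $\delta$ for the connecting maps of $0\to I\to\cO_X\to\cO_Z\to0$.

\begin{lm}\label{lm:rep}
If $p+a\notin\Bs|L|$, then $H^0(I\otimes L_a)=0$, and for $i\ge0$ the identity of $H^{i+1}(I\otimes L_a)$ factors as
$$H^{i+1}(I\otimes L_a)\longrightarrow H^i(Z,\cU[1]\otimes L_a)\xrightarrow{\ \xi_p\ }H^i(Z,L_a)\xrightarrow{\ \delta\ }H^{i+1}(I\otimes L_a).$$
\end{lm}
\begin{proof}
No member of $|L|$ contains $p+a+K(L)$, which gives the first claim. Choose $\vartheta\in H^0(L)$ with $\vartheta(p+a)\ne0$. By the theorem of the cube, multiplication by $\vartheta(p+q+a-z)$ maps $\pr_1^*L_a$ to $\cM\otimes\pr_2^*L_a$. This defines the first arrow. For $u\in H^i(Z,L_a)$ the first two arrows send $\delta u$ to
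$$\vartheta(p+a)\,u-\sum c_k\,u(p+k)\,\vartheta(q+a-k).$$
The sum occurs only for $i=0$, and it extends to $X$, so $\delta$ kills it. It remains to note that $\delta$ is onto and to rescale $\vartheta$.
\end{proof}

\subsection{The support of the obstruction}
Assume $n\ge1$, and let $\omega_Z:=\mathcal Ext^{N-n}(\cO_Z,\cO_X)$. For a torsion point $\alpha$, a \emph{defect with twist $\alpha$} is a non-zero element of
$$H^0(\omega_Z\otimes M_\alpha^{-1})=H^{n+1}(I\otimes M_\alpha)^\vee=\Hom(I,M_\alpha^{-1}[N-n-1]).$$
The twist matters only modulo $K(L)$.

\begin{df}
The ideal $I$ is \emph{admissible} if there are finite unions of torsion cosets $V^j$, for $j\ge1$, such that the following hold.
\begin{itemize}
\item[(A1)] $H^j(I\otimes M_s)=0$ for $s\notin V^j$.
\item[(A2)] If $j\ge2$, $v\ne0$, and the complex $(H^\bullet(I\otimes M_s),\cup v)$ is not exact in degree $j$, then $v$ is tangent to a component of $V^j$ through $s$.
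\item[(A3)] On a dense open subset of a component where two defects are non-zero, their ratio is a flat section of a torsion line bundle.
\end{itemize}
\end{df}

\begin{lm}\label{lm:flat}
Let $\cF$ be the lowest Hodge piece of a mixed Hodge module $Q$ supported on $Z$. If there is a map $\cF\to L^2|_Z$ that is generically onto along each $n$-dimensional component, then {\rm(A3)} holds.
\end{lm}
\begin{proof}
After an isogeny we may assume that both twists are zero. A defect gives a linear form on $H^n(\cF)$, the top Hodge piece of $H^n(Q)$. On a dense open subset $S^\circ$ of a component, $Q$ is a variation $\mathbb V$, and $H^n_c(S^\circ,Q)$ is a Tate twist of its largest constant quotient $\mathbb V'$. So on $S^\circ$ the map $\cF\to\omega_Z$ given by the defect is the surjection $F^{\rm top}\mathbb V\to F^{\rm top}\mathbb V'\otimes\cO$, followed by a constant linear form. Two such maps are either proportional with a constant factor or pointwise independent. The second case cannot occur, as both factor through $L^2|_Z$.
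\end{proof}

For a stable component $S$ of an admissible ideal we consider the condition
\begin{equation}\label{eq:H}
\dim\pi_B(S)\ge j-1\quad\text{for every torsion coset }\alpha+B\subset V^j.
\end{equation}

\begin{lm}\label{lm:supp}
Assume \eqref{eq:H}, and let $p\in S$ be very general. Then $H_i(\cU^\vee)=0$ for $i\ge2$, so $\xi_p$ is a section of the sheaf $H_1(\cU^\vee)$. Let $q$ be a very general point of a component of its support. Let $s=p+q$ be generic in $\alpha+B$, and put $r=\dim\pi_B(S)$. Then:
\begin{enumerate}
\item $q$ is a very general point of a component $Z'$ of $Z$ such that $\pi_B(Z')=\pi_B(\alpha-S)$.
\item The form $\ev$ on $H^0(Z,M_s)$ is non-zero, and equals $f\mapsto\lambda(\delta f\cup v_1\cup\dots\cup v_r)$ for some vectors $v_i$ and some $\lambda\in H^{r+1}(I\otimes M_s)^\vee$. In particular $\alpha+B\subset V^{r+1}$.
\item If $B=0$, then near $q$ the section $\xi_p$ is annihilated by $\fm_q$.
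\end{enumerate}
\end{lm}
\begin{proof}
We first bound depths. The support $D_k$ of $\mathcal Ext^{N-k}(\cO_Z,\cO_X)$ has dimension at most $k$, and its $k$-dimensional components are components of $Z$. For a scheme point $x\in Z$ the depth of $\cO_{Z,x}$ is the minimum of $k-\dim\bar x$ over all $k$ with $x\in D_k$. Suppose $p+\bar x$ lies in a torsion coset $\alpha+B$. Then $\bar x$ lies over a very general point of $\pi_B(\alpha-S)$, so
\begin{equation}\label{eq:depth}
\op{depth}\cO_{Z,x}\ge\dim\pi_B(S).
\end{equation}
Equality forces $\bar x$ to be a component of a very general fiber of a component $Z'$ that maps onto $\pi_B(\alpha-S)$.

Let $U_j\to\dots\to U_1\to U_0$ be a minimal free complex representing $\cU^\vee$ at $x$. By (A1), \eqref{eq:H} and \eqref{eq:depth}, the depth is at least $j-1$. The acyclicity lemma then gives $H_i(\cU^\vee)=0$ for $i\ge2$. Let $\Phi$ be the given component of $\Supp\xi_p$, and $x$ its generic point. There the module $C=\op{coker}(U_2\to U_1)$ contains $\xi_p$, so it has depth zero. Its projective dimension is $j-1$. By the Auslander--Buchsbaum formula equality holds in \eqref{eq:depth}, and $j-1=r$. This proves (1).

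Let $R$ be the local ring of a smooth slice in $Z'$ transverse to $\Phi$ at $q$, and $\tau$ its tangent space, of dimension $r$. By generic flatness, $\xi_p$ gives a non-zero element of $H^0_\fm(C\otimes R)$. The linear part of $U_\bullet\otimes R$ is dual to the complex in (A2), with $v$ ranging over $\tau$. A component $\alpha'+B'$ of $V^i$ through $s$ contains $\alpha+B$, so $\tau\cap T_0B'$ has codimension $\dim\pi_{B'}(S)\ge i-1$ in $\tau$. By (A2) and the acyclicity lemma, the linear part is exact in degrees $\ge2$.

Hence $\gr_\fm(C\otimes R)$ has a linear resolution, and its finite length submodule lies in degree zero. So every non-zero element of $H^0_\fm(C\otimes R)$ is a minimal generator. Thus $\fm\xi_p=0$, which gives (3), and $\xi_p$ spans a direct summand $R/\fm$ of $C\otimes R$. The Koszul complex is then a direct summand of the resolution. This gives (2), with $v_1,\dots,v_r$ a basis of $\tau$.
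\end{proof}

We call a stable component \emph{good} if \eqref{eq:H} holds and only the case $B=0$ occurs in Lemma~\ref{lm:supp}.

\subsection{Good components}
Let $\Psi(\cF):=R\pr_{2*}(\pr_1^*\cF\otimes m^*L)$, a complex with fibers $R\Gamma(\cF\otimes L_a)$. Then $\Psi(\cF)\otimes L^{-1}$ is the pullback to $X$ of the Fourier--Mukai transform of $\cF\otimes L$. Writing $d=\chi(L)$, we get
\begin{equation}\label{eq:ch}
\ch\Psi(I)\cdot e^{-\ell}=d\,e^{-\ell}-\eta,
\end{equation}
where $\eta:=\ch\Psi(\cO_Z)\cdot e^{-\ell}$ has no terms of codimension greater than $n$.

\begin{prop}\label{prop:good}
{\rm(1)} Let $n\ge0$. If $H^j(I\otimes M_s)=0$ for all $s$ and all $j\ge1$, and $Z$ has a stable component, then $|L|$ has a base divisor.

{\rm(2)} Let $I$ be admissible, let $Y$ be a union of good components, and put $\TT=\TT(Y)$. Suppose that some component $S$ of $Y$ is not a translate of an abelian subvariety, and satisfies $\dim(S+\TT)\le N-2$. Then:
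\begin{itemize}
\item $\dim(S+\TT)=N-2$;
\item up to scalars there is exactly one defect $e$, say with twist $\alpha$;
\item for each component $S'$ of $Y$, the defect is non-zero on $\alpha+k-S'$ for some $k\in K(L)$;
\item if $G$ is the fiber of $e:I\to M_\alpha^{-1}[N-n-1]$, then $\Psi(G)$ is supported on $\TT$.
\end{itemize}
\end{prop}
\begin{proof}
(1) Let $S$ be stable. Here $\cU$ is a vector bundle, so $\xi_p=0$. By Lemma~\ref{lm:rep}, $\Psi(I)$ is supported on $\TT(S)$. By \eqref{eq:ch}, $\ell^{n+1}$ is a combination of classes of subvarieties of $\TT(S)$. Evaluating on an $(n+1)$-plane containing a tangent space $T_zS$, we find such a subvariety of dimension $N-n-1$ with a tangent space that meets $T_zS$ trivially. Its sum with $S$ is a base divisor.

(2) Choose finitely many very general points $p$ of components of $Y$, at least one on each, such that $\TT=\bigcap_p(\Bs|L|-p)$. Let $\Lambda$ be any finite set of torsion points containing all the sets $p+\Supp\xi_p$. For each line bundle $M_\alpha$ with $\alpha\in\Lambda$ choose a basis of defects, and call all of these $e_i$, with twists $\alpha_i$. They give a map $\Psi(I)\to\cH[-n-1]$, where $\cH$ is the vector bundle $\bigoplus_i\Psi(M_{\alpha_i}^{-1})[N]$.

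By Lemma~\ref{lm:supp}(3) and duality, $\xi_p$ factors as
$$\cU[1]\longrightarrow\bigoplus_{q\in\Supp\xi_p}\CC(q)[-n]\longrightarrow\cO_Z,$$
and the first map factors through $\bigoplus_qH^{n+1}(I\otimes M_{p+q})[-n]$. So Lemma~\ref{lm:rep} has two consequences.
\begin{itemize}
\item[(a)] Outside $\TT$ we have $\Psi(I)=\cE[-n-1]$ for a subbundle $\cE\subset\cH$.
\item[(b)] If $p+a\notin\Bs|L|$, a section of $\omega_Z\otimes L_a^{-1}$ is determined by its values on $\Supp\xi_p$.
\end{itemize}
Extend $\cE$ to a saturated subsheaf of $\cH$. Our aim is to show that $\cE=\cH$ has rank $d$.

The fiber $\cH_a^\vee=\bigoplus H^0(M_{\alpha_i}\otimes L_a^{-1})$ consists of tuples $(\vartheta_i(z-a))$ with $\vartheta_i\in H^0(L_{-\alpha_i})$. This identifies $\cH\otimes L^{-2}$ with a direct sum of torsion line bundles. The annihilator $\cK_a$ of $\cE_a$ consists of the tuples with $\sum\vartheta_i(z-a)e_i(z)=0$ on $Z$. By (b) and semicontinuity, for general $(p,a)\in S\times X$ it is enough to impose this at the points $\beta-p$, for those $\beta\in\Lambda$ with $\beta-S\subset Z$.

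Pass to the universal cover, trivialize the torsion line bundles by flat sections, and let $p$ vary in a small open set. By (A3) the conditions become
$$\sum_i\kappa_{\beta i}\,\vartheta_i(\beta-p-a)=0$$
with constants $\kappa_{\beta i}$. They depend only on $p+a$, while $\cK_a$ does not depend on $p$. So $a\mapsto\cK_a$ is constant in all directions tangent to $S$, and hence along the abelian subvariety $B_0$ generated by $S-S$. Therefore $\epsilon:=\ch(\cE\otimes L^{-2})$ is pulled back from $X/B_0$.

By (a) and \eqref{eq:ch}, the class
\begin{equation}\label{eq:zeta}
\zeta:=d\,e^{-\ell}+(-1)^ne^{\ell}\epsilon-\eta
\end{equation}
is a combination of classes of subvarieties of $\TT$. Since $\dim(S+\TT)\le N-2$, its term $\zeta_{n+1}$ vanishes on $T_zS\oplus\CC u$ for every unit vector $u\perp T_zS$. As $T_zS\subset T_0B_0$, this reads
$$d-\epsilon_0-\epsilon_1(u,u)=0,$$
where $\epsilon_1$ is viewed as a Hermitian form. Because $S$ is not a translate of $B_0$, we can take $u\in T_0B_0$. This gives $\epsilon_0=d$, and then $\epsilon_1=0$.

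So $\cE\otimes L^{-2}$ is a flat subbundle. Thus $\cK_a$ is constant, and splits according to the distinct bundles $M_{\alpha_i}$. For one such bundle, a tuple in $\cK_a$ satisfies $\sum e_i(z)\vartheta_i=0$ for every $z$, so it is zero. Hence $\cE=\cH$ has rank $d$, and there is exactly one $e_i$. As $\Lambda$ can be enlarged at will, the defect is unique. The claim on $G$ now follows from (a), and the claim on $S'$ from (b) and Lemma~\ref{lm:supp}(2). Finally $\zeta_{n+2}$ is a non-zero multiple of $\ell^{n+2}$, so $\dim(S+\TT)\ge N-2$ as in (1).
\end{proof}

\section{The base locus of a polarization}\label{sec:base}
\begin{proof}[Proof of Theorem~\ref{thm:base}]
Suppose $X$ has no abelian subvariety as in the conclusion. All non-zero abelian subvarieties of $X$ inherit this property, and none of their linear systems has a base divisor. Let $S$ be the given subvariety, which we take irreducible, and $B$ its stabilizer. By \eqref{eq:compl} the set $(S+K(L))\cap B^\perp$ is invariant under $K(L|_{B^\perp})$. Restricting a member of $|L|$ to a general translate of $B^\perp$, we see that $B^\perp$ also satisfies the hypothesis. So we may assume $B=0$.

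\smallskip
\emph{A multiplier ideal.} The base ideal $\fb$ has log canonical threshold $\gamma\le2$. The multiplier ideal $\cJ(\fb^\gamma)$ defines a reduced $K(L)$-invariant subscheme $Z$; we refer to \cite{Laz} for multiplier ideals. Let $S'$ be a component of $Z$ of maximal dimension, and $X_1$ the complement of its stabilizer. Let $\fa$ be the restriction of $\fb$ to a general translate of $X_1$ along this stabilizer. By generic restriction and \eqref{eq:compl}, any component $S_1$ of $S'\cap X_1$ is a stable component for the ideal $I=\cJ(\fa^\gamma)$ on $X_1$. It has trivial stabilizer. If $\gamma<2$, Nadel vanishing and Proposition~\ref{prop:good}(1) give a base divisor. So $\gamma=2$ and $S\subset Z$.

Suppose $n=\dim S_1\ge1$. We claim that $I$ is admissible and $S_1$ is good. On a log resolution of $\fa$, let $H$ be the moving part of the linear system, and let $E$ be the sum of the divisors with discrepancy $-1$ for $\fa^2$. Then $I\otimes L^2$ and $L^2/(I\otimes L^2)$ are the direct images of $\omega(2H)$ and $\omega_E(2H)$. Take the double cover branched along a general member of $|4H|$. The two sheaves become direct summands of $f_*\omega_{X'}$ and $f_*\omega_{E'}$, where $X'$ is smooth, $f$ is generically finite, and $E'$ has normal crossings. So (A1) follows from (H3), (A2) from the theorem of Green and Lazarsfeld on derivative complexes \cite{GL}, and (A3) from Lemma~\ref{lm:flat}.

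Let $\alpha+B\subset V^j$. By (H2) and (H3), the sheaf $R^j\pi_{B^\perp*}(I\otimes M_\alpha)$ is non-zero and torsion free. So the zero locus of $I$ meets the general fiber of $\pi_{B^\perp}$ in dimension at least $j-1$, and
$$j-1\le n-\dim B\le\dim\pi_B(S_1).$$
The second inequality is strict if $B\ne0$, which proves the claim. By Proposition~\ref{prop:good}(2) we conclude:
\begin{equation}\label{eq:concl}
\text{if }\dim S_1\ge1,\text{ then $I$ has a defect and }\op{codim}\Bs|L|_{X_1}|=2.
\end{equation}

\emph{Codimension two.} Take $S'=S$, so that $X_1=X$, and let $d=\chi(L)\ge3$. If $N=2$, there are at least $d^2$ base points, so $d^2\le2d$, which is false. If $N\ge3$, let $Y\supset Z$ be the intersection of two general members. Then $\omega_Y=L^2|_Y$, so a defect is a section of $\cP_\alpha^{-1}|_Y$ annihilated by $I$. By the Koszul resolution it extends to $X$, so it is a non-zero constant, and $Y=Z$. The Koszul resolution then gives $d=2$, a contradiction.

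\emph{Codimension four.} By the previous case, the base loci on $X$ and on $X_1$ have codimension at least three. So $S_1$ is a point, by \eqref{eq:concl}.

If $Z$ has codimension three, then $\dim X_1=3$. Let $d_1=\deg X_1\ge2$. The ideal $\fa$ has finitely many zeros, and its threshold is $2$ at $d_1^2$ of them. Its multiplicity there is at least $(3/2)^3$ by \cite{dFEM}, so $4d_1^2\le6d_1$. This is false.

Otherwise we take $S'=S$, so that $N=4$. The common singular points of the members lie in $Z$, so a general member $\{s=0\}$ has isolated singularities. Intersect it with two more general members, and then with a general derivative $\partial_vs$, which is a section of $L$ on $\{s=0\}$. We get a finite scheme of length $24d$, with length at least $8$ at each common singular point. Thus $8d^2\le24d$. So $d=3$, and there are exactly nine such points, each of length $8$. The involution $-1$ fixes one of them, and has both eigenvalues on $H^0(L)$. So some section is odd at that point, and vanishes there to order three. The length there is then at least $12$, a contradiction.
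\end{proof}

\section{The singular locus of the theta divisor}\label{sec:sing}
From now on $\Theta$ is symmetric.

\subsection{Symmetric summands}
\begin{lm}\label{lm:sym}
Suppose $\dim\Sing\Theta\le g-4$. There are no irreducible subvarieties $Y_1,Y_2$, of positive dimensions adding up to $g-1$, with $Y_1+Y_2=\Theta$ and $Y_1-Y_2\subset\Theta$.
\end{lm}
\begin{proof}
Suppose there are, and let $k=\dim Y_1$. Since $\Theta$ has rational singularities \cite{EL}, no non-zero invariant holomorphic form of degree $\dim Y_i$ vanishes on $Y_i$ \cite[Thm.~1]{Schr}. On the product of resolutions of $Y_1$ and $Y_2$ consider the maps $\sigma_\pm(z,a)=z\pm a$. At a general point both differentials have image $T_zY_1+T_aY_2$. So both maps have the same composition with the Gauss map of $\Theta$. If $\Delta_\pm$ is the fixed divisor of the sections $\sigma_\pm^*\partial_v\theta$, it follows that
$$[\Delta_+]-[\Delta_-]=\sigma_+^*\ell-\sigma_-^*\ell=c\sum_i(dz_i\wedge d\bar a_i+da_i\wedge d\bar z_i),\qquad c\ne0,$$
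in orthonormal coordinates $x_i$ on $A$.

Let $\omega=dx_1\wedge\dots\wedge dx_{g-2}$. Write $\sigma_\pm^*\omega=\omega'_\pm+\omega''_\pm$, where the terms have degrees $k$ and $k-1$ in $dz$. Since $\sigma_\pm(\Delta_\pm)\subset\Sing\Theta$, pullbacks of holomorphic forms of degree at least $g-3$ vanish on $\Delta_\pm$. So $\sigma_\pm^*\omega$ vanishes there, and so does
$$\sum_idz_i\wedge\sigma_\pm^*(\iota_{\partial_i}\omega)=k\,\omega'_\pm+(k-1)\,\omega''_\pm.$$
Hence $\omega'_+=\pm\omega'_-$ vanishes on both divisors. It follows that
$$\int\sum_ida_i\wedge d\bar z_i\wedge\omega'_+\wedge\bar\psi=0$$
for every holomorphic $(g-2)$-form $\psi$.

Take $\psi=dz_1\wedge\dots\wedge dz_{k-1}\wedge\psi_2$. Here $\psi_2$ is chosen so that $\int_{Y_2}da_J\wedge\bar\psi_2$ is $1$ for $J=\{k,\dots,g-2\}$, and $0$ for all other $J$. The integral is then a non-zero multiple of
$$\sum_{i=k}^{g-2}\int_{Y_1}|dz_1\wedge\dots\wedge dz_{k-1}\wedge dz_i|^2>0,$$
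a contradiction.
\end{proof}

\begin{cor}\label{cor:node}
If $\dim\Sing\Theta=g-4\ge1$, then the Hodge ideal $I_1(\Theta)$ is trivial outside at most one point. The transversal singularity of $\Theta$ at a general point of each $(g-4)$-dimensional component of $\Sing\Theta$ is a node.
\end{cor}
\begin{proof}
No twist of $I_1(\Theta)\otimes\cO(2\Theta)$ has higher cohomology \cite[Thm.~28.2]{MuP}. By \cite{MeP,HJ} its zero scheme $Y_1$, if non-empty, is integral, and $Y_1+Y_2=\Theta$ for an irreducible $Y_2$ of dimension $g-1-\dim Y_1$. As $Y_1=-Y_1$, Lemma~\ref{lm:sym} shows that $Y_1$ is a point. So the transversal singularity has minimal exponent at least two, and in four variables this forces a node.
\end{proof}

\begin{conv}
A ppav \emph{satisfies $(*)$} if $g\ge6$, $\dim\Sing\Theta=g-4$, and it lies in no $\cA^2_{t,g-t}$ with $2\le t\le g/2$. It is then indecomposable. By a \emph{top component} we mean a component of $\Sing\Theta$ of dimension $g-4$. In the rest of this section $A$ satisfies $(*)$.
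\end{conv}

\begin{lm}\label{lm:stab}
The stabilizer of a divisor on $\Theta$, or of a top component, is either zero or an elliptic curve of degree two. For any elliptic curve $E$ of degree two, all members of the pencil $|L|$ on $P=E^\perp$ are prime and have rational singularities.
\end{lm}
\begin{proof}
The first claim follows from \eqref{eq:theta} and Theorem~\ref{thm:base}, applied to the complement of the stabilizer. The members of the pencil are the fibers of $\Theta\to A/P$. Suppose one of them is $M+M'$. The stabilizers of $M$ and $M'$ have dimension at most one, so the polynomial $\chi(xM+M')$ has at least $g-2$ positive integer coefficients. But its value at $1$ is $2$. Finally, by Debarre and Hacon \cite{DH}, a prime divisor in an indecomposable polarization of degree two has rational singularities when the dimension is at least three.
\end{proof}

\subsection{The weighted Hodge ideal}\label{sec:hodge}
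Let $(X,D)$ be either $(A,\Theta)$, or $P=E^\perp$ with a very general member of its pencil. We assume that $n:=\dim\Sing D$ equals $N-4$. Let $\cW\subset\cO_X(*D)$ be the part of weight at most $N+1$. It is an extension of $\IC_D(-1)$ by $\cO_X$, and the quotient $\cQ$ is supported on $\Sing D$. Since $D$ has rational singularities, $F_0\cW=L$ and $F_0\cQ=0$. Write $F_1\cW=\fw\otimes L^2$, so that $\fw$ is a weighted Hodge ideal in the sense of \cite{Ola}. Then $F_1\cQ=(I_1(D)/\fw)\otimes L^2$.

Let $I$ be the radical of $\fw$, and $Z\subset\Sing D$ its zero locus. By (H1) and Corollary~\ref{cor:node}, $I/\fw$ has finite support. Along a dense open subset $S^\circ$ of each $n$-dimensional component of $\Sing D$ we have $\cQ=\LL(-3)[n]$, where $\LL$ is the sign local system of the two rulings of the node. So $Z$ contains all these components.

The complex $\gr_F^{N-1}\DR(\cW)$ is $L^{\oplus N}\to\fw\otimes L^2/L$. Hence, for $j\ge1$,
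\begin{equation}\label{eq:hodge}
H^j(\fw\otimes M_s)=\gr_F^{N-1}H^j(\cW\otimes\CC_s).
\end{equation}
The Gysin map $H^j(\IC_D\otimes\CC_s)(-1)\to H^{N+1+j}(X,\CC_s)$ is onto for $j\ge0$. So for $j\ge1$ its kernel is $H^j(\cW\otimes\CC_s)$, which is therefore pure. As $X\setminus D$ is affine, the map $H^{j-1}(\cQ\otimes\CC_s)\to H^j(\cW\otimes\CC_s)$ is onto for $j=1$, and bijective for $j\ge2$. We record two consequences.

First, decompose $F_1W_{N+2}\cQ=\bigoplus\cF_Y$ by strict supports $Y$. By purity,
\begin{equation}\label{eq:pure}
\bigoplus H^0(\cF_Y\otimes\cP_s)\longrightarrow H^1(\fw\otimes M_s)\quad\text{is onto}.
\end{equation}
Second, $H^{n+1}(\cW\otimes\CC_\alpha)$ is a quotient of $\bigoplus H^{2n}_c(S^\circ,\LL\otimes\CC_\alpha)(-3)$. It has type $(N-1,N-1)$, so it is dual to the space of defects. In particular a defect is a collection of flat sections of $\LL\otimes\CC_\alpha^{-1}$.

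\begin{lm}
The ideal $I$ is admissible, with $V^j=\{s:H^j(\fw\otimes M_s)\ne0\}$.
\end{lm}
\begin{proof}
The map $H^j(\fw\otimes M_s)\to H^j(I\otimes M_s)$ is onto for $j=1$ and bijective for $j\ge2$. So (A1) follows from \eqref{eq:hodge} and (H3), and it suffices to check (A2) for $\fw$. If $\widetilde D$ is a resolution, then $\gr_F^{N-2}\DR(\IC_D)$ is a direct summand of the direct image of $\Omega^{N-2}_{\widetilde D}[1]$. By \cite{GL,PS}, the cohomology of its derivative complex at $s$ in the direction $v$ has the same dimension as its cohomology at $s+tv$, for small $t\ne0$. The target of the Gysin map is exact under $\cup v$, so (A2) passes to the kernel. Lemma~\ref{lm:flat} gives (A3).
\end{proof}

Fix a torsion coset $\alpha+B$, and put $\pi=\pi_{B^\perp}$ and $b=\dim B^\perp$. For $j\ge1$ let $Q^j$ be the kernel of the Gysin map on $\cH^j\pi_*(\IC_D\otimes\CC_\alpha)$. We call a simple summand $Q$ of $Q^j$ \emph{relevant} if $\gr_F^{N-2}\DR(Q)\ne0$. By (H3) and \eqref{eq:hodge}, a relevant summand exists whenever $\alpha+B\subset V^j$.

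\begin{lm}\label{lm:amp}
Let $W$ be the support of a relevant summand $Q$ of $Q^j$, and let $D_w$ be the fiber of $D$ over a general $w\in W$. One of the following holds.
\begin{enumerate}
\item $W=X/B^\perp$ and $j\le b-3$.
\item $W$ is a divisor, $j\le b-2$, and $D_w$ is not a prime divisor with rational singularities. If $j=b-2$, the preimage of $D_w$ under some isogeny onto $B^\perp$ is reducible.
\end{enumerate}
\end{lm}
\begin{proof}
If $W=X/B^\perp$, then \eqref{eq:hodge} on the general fiber gives $j-1\le\dim\Sing D_w\le b-4$. So let $W$ have codimension $c\ge1$.

The kernel of $\QQ_D[N-1]\to\IC_D$ is $\mathbb D(\cQ)(-N)$. The pure pieces of $\cQ$ have weight at least $N+2$, and their $\gr^p_F\DR$ vanishes for $p\ge N$. By polarizability it also vanishes for $p\le2$. So the kernel has $\gr^p_F\DR=0$ for all $p\ge N-2$, and the same holds for its direct images. Therefore $Q$ lies in the image of $\cH^j\pi_*(\CC_\alpha|_D[N-1])$.

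Now take stalks at $w$ of the perverse truncations ${}^p\tau_{\le j}$. The stalk of $Q$ has $F^{b-2+c}\ne0$, and the truncated target of the Gysin map has no stalk in this degree. We obtain a non-zero class in
$$F^{b-2+c}H^{b-1+j+c}(D_w,\CC_\alpha)$$
that is killed by the Gysin map to $B^\perp$. In particular $\dim D_w\ge b-2+c$.

If $c\ge2$, then $c=2$, $D_w=B^\perp$, and $j\le b-1$. So $b\ge2$ and $B^\perp$ stabilizes a divisor on $\Theta$, against Lemma~\ref{lm:stab}. Thus $c=1$ and $j\le b-2$. For a prime divisor with rational singularities the Gysin map on $F^{b-1}$ is the isomorphism $H^{j+1}(\omega_{D_w}\otimes\cP_\alpha)\to H^{j+2}(B^\perp,\cP_\alpha)$, so $D_w$ is not such a divisor. If $j=b-2$, the class has top degree, so $D_w$ becomes reducible on the cover that trivializes $\CC_\alpha$.
\end{proof}

\subsection{Components that are products}
We now exclude the extreme case of Lemma~\ref{lm:amp}(2) over a component that is a product.

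\begin{lm}\label{lm:prod}
Let $B\subset A$ have complement $B'$ of dimension $b\ge3$. Let $S_1\subset B$ be a prime divisor, and $S_2\subset B'$ a subvariety of codimension three, with $S_1+S_2\subset\Sing\Theta$. Then for very general $w\in S_1$ the divisor $D_w=\{y\in B':\theta(w+y)=0\}$ has irreducible preimage under every isogeny onto $B'$.
\end{lm}
\begin{proof}
Suppose not. Let $B_0$ be the stabilizer of $S_1$, and $B_1$ its complement in $B$. Put $h=\dim B_1$, $d=\deg B$, and $d_1=\deg B_1$. By Lemma~\ref{lm:stab} and \eqref{eq:compl} there are two cases.
\begin{itemize}
\item[(I)] $B_0=0$, $h+b\ge6$, and $d_1=d$.
\item[(II)] $B_0$ is an elliptic curve and $h+b\ge5$. Either $d_1\ge d$, or $B=B_0\times B_1$ and $d_1=d/2$.
\end{itemize}
We compute on $B_0\times B_1\times B'$, where $\ell=\ell_0+\ell_1+\ell'$. In case (I) factors $\ell_0$ are to be omitted.

\smallskip
\emph{Step 1: the orbit of $S_1$ is large.} The divisor $(S_1+B')\cap B_1$ is the $K(L|_{B_1})$-orbit of a prime ample divisor $S_1'$. Let $\kappa\,\ell_1^h$ be its intersection number with $\ell_1^{h-1}$, and let $\chi=\chi(S_1')$. At most $\chi$ translations preserve $S_1'$, so the orbit has at least $d_1^2/\chi$ components. By the Hodge index inequality,
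$$\kappa\ge d_1(d_1/\chi)^{1-1/h}.$$
Take a general $y\in B_0+S_2$. The section $\theta(\cdot+y)$ on $B_1$ vanishes doubly on $S_1'$. It is non-zero if $L|_{B'}$ has no base points, and then $d_1\ge2^h\chi$. If it is zero, some first derivative of $\theta$ is a non-zero section that vanishes on $S_1'$, so $d_1\ge\chi$. Thus
\begin{equation}\label{eq:kappa}
\kappa\ge d_1,\qquad\text{and}\qquad\kappa\ge2^{h-1}d_1\ \text{ if $L|_{B'}$ has no base points.}
\end{equation}

\emph{Step 2: an upper bound.} Along $\Sing D_w$ all derivatives of $\theta$ tangent to $S_1+B'$ vanish, because $w$ is general. The remaining derivative is a section of $L$ there, and $\Theta$ is singular at its zeros. So $D_w$ is reduced. Let $\Sigma_w$ be the part of $\Sing D_w$ of dimension $b-2$, and put $\sigma=\Sigma_w\cdot\ell'^{\,b-2}/b!$. The zeros on $\Sigma_w$ sweep out top components. At a general zero $\Theta$ has a node, so locally $\theta=xy+st$ with $S_1+B'=\{s=0\}$. Hence $D_w$ has two transverse branches along $\Sigma_w$, and the zeros are simple.

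Intersect $\Theta$ with three general derivatives of $\theta$. This gives an effective cycle of class $\ell^4$ that contains every top component at least twice. Its degree against $\ell_0\ell_1^{h-1}\ell'^{\,b-3}$ yields $2\kappa\sigma\le4d$. In case (II) we can take the first derivative along $B_0$, and then $S_1+S_2$ occurs at least four times. So
\begin{equation}\label{eq:bez}
\kappa\sigma\le2d,\quad\text{with strict inequality in case (II).}
\end{equation}

\emph{Step 3: $D_w$ is irreducible.} Suppose $D_w=M+M'$. Every component of $D_w$ sweeps out a divisor on $\Theta$. So the stabilizers of the components, and those of $M$ and $M'$, are zero or elliptic curves of degree two. The pairs $(x,x')$ with $t_x^*M+t_{x'}^*M'\sim D_w$ form a group whose two projections have codimension at most one. No component of $D_w$ is a translate of an abelian subvariety, so these divisors have no common point. Hence $\kappa\ge2^{h-1}d_1$.

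If $M$ and $M'$ are ample, their mixed intersection numbers are at least $b!$, and so $\sigma\ge2^{b-2}$. Then $\kappa\sigma\ge2^{h+b-3}d_1$, against \eqref{eq:bez}.

So let $M$ have stabilizer $E\ne0$. The divisor on $\Theta$ swept out by $M$ lies in $E+\Bs|L|_{E^\perp}|$, whose class is $(\ell-\ell_E)^2$. The class $\bar\ell=\ell'-\ell_E$ comes from $B'/E$, where $\bar\ell^{\,b-1}/(b-1)!=d/2$ and $M$ is ample. Taking degrees against $\ell_0\ell_1^{h-1}\ell_E\bar\ell^{\,b-2}$ gives $\kappa\,(2/d)^{1/(b-1)}\le2$, and therefore
$$2^{h-1}(d/2)^{(b-2)/(b-1)}\le2.$$
On the other hand, the polynomial $\chi(xM+M')$ has real non-positive roots. Either it has $b-1$ non-zero roots, or it has $b-2$ and both extreme non-zero coefficients are at least two. So its value $d$ at $1$ is at least $2^{b-1}$. This is a contradiction, because $h\ge2$ or $b\ge4$.

\smallskip
\emph{Step 4: the remaining case.} Now there is an isogeny of degree $k\ge2$ under which $D_w$ pulls back to a sum of $k$ distinct translates of a prime divisor $M$. Hence
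$$d=k^{b-1}\chi(M),\qquad\sigma\ge\frac{k-1}{2k}\,d\ge\frac d4.$$
By \eqref{eq:bez} we have $\kappa\le8$, with strict inequality in case (II).

Let $\chi(M)\ge2$, so that $d\ge2^b$. If $b\ge4$, this contradicts $\kappa\ge d_1$. If $b=3$, the base locus on $B'$ is finite by Lemma~\ref{lm:stab}, and is empty because $d^2>6d$. This contradicts $\kappa\ge2^{h-1}d_1$.

Let $\chi(M)=1$. Only countably many members of $|L|_{B'}|$ arise in this way, so $D_w$ does not depend on $w$. By \eqref{eq:theta} the sections on $B$ that vanish on $S_1$ form a hyperplane. This excludes $B=B_0\times B_1$ in case (II), so $d_1\ge d$. Choose $x\in K(L|_B)$ moving the hyperplane. Then $S_1\cap(S_1+x)$ lies in the base locus on $B$. By Lemma~\ref{lm:stab} it is empty, so $h=1$. Then $\kappa\ge d\ge2^{b-1}$, with $b\ge5$ in case (I) and $b\ge4$ in case (II). This is again a contradiction.
\end{proof}

\begin{prop}\label{prop:allgood}
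Let $(X,D)$ and $I$ be as in Section~\ref{sec:hodge}, and let $S$ be a stable component. If $S$ has trivial stabilizer, then it is good. If $X=A$ and $S$ has stabilizer $E\ne0$, then it is good provided that on every $E$-invariant top component $\LL$ is the restriction of a torsion local system on $A$.
\end{prop}
\begin{proof}
Let $\alpha+B\subset V^j$, and keep the notation of Lemma~\ref{lm:amp}. For $B=0$, condition \eqref{eq:H} is clear. If $B$ does not stabilize $S$, then $\dim\pi_B(S)\ge b-3\ge j-1$. If $B=E$, then Lemma~\ref{lm:stab} excludes case (2) of Lemma~\ref{lm:amp}, so $\dim\pi_B(S)=b-4\ge j-1$. Thus \eqref{eq:H} holds.

Suppose $B\ne0$ occurs in Lemma~\ref{lm:supp}. By \eqref{eq:pure} there is a section $f$ of some $\cF_Y\otimes\cP_s$ with $\ev(f)\ne0$. Then $Y$ contains $q$ or some $p+k$. So $Y$ is $Z'$ or $S+k$, and $\dim\pi_B(Y)=r$. By Lemma~\ref{lm:supp}(2), the map
$$H^r(\cF_Y\otimes\cP_s)\longrightarrow H^{r+1}(\fw\otimes M_s)$$
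is non-zero. By (H2) and (H3), $Q^{r+1}$ has a relevant summand with support $\pi(Y)$, and the general fiber of $Y\to\pi(Y)$ has dimension at least $r$. Hence $Y=S_1+S_2$, with $S_1\subset B$ and with $S_2\subset B^\perp$ of dimension $r$.

Suppose $B$ does not stabilize $S$. Then $r=b-3$, so we are in case (2) of Lemma~\ref{lm:amp} with $j=b-2$. For $X=A$ this contradicts Lemma~\ref{lm:prod}. For $X=P$ there are only countably many choices of $B$ and $S_2$. As $D$ moves in the pencil, $S_1$ sweeps out a divisor in $B+P^\perp$, and Lemma~\ref{lm:prod} applies to that divisor.

Suppose $B=E$. Then we are in case (1), so $Y$ is an $E$-invariant top component. By assumption $\cF_Y\otimes\cP_s$ is the direct image of the canonical bundle of a resolution of $Y$, twisted by a flat line bundle that is non-trivial on $E$. It has no sections, a contradiction.
\end{proof}

\section{The Jacobian and bielliptic loci}\label{sec:end}

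\subsection{The Jacobian locus}
\begin{prop}\label{prop:jac}
Let $A$ satisfy $(*)$, let $Y$ be the union of the top components, and suppose that all of them are good.
\begin{enumerate}
\item Every four-dimensional subspace of $T_0A$ is complementary to some tangent space of $Y$.
\item There is a unique defect. Its twist $\alpha$ satisfies $2\alpha=0$ and $Y+\alpha=Y$.
\item If $\alpha=0$, then $A$ is a Jacobian.
\end{enumerate}
\end{prop}
\begin{proof}
The set $\TT=\TT(Y)$ is symmetric. So Lemma~\ref{lm:sym}, applied to threefolds in $\TT$, gives $\dim(S+\TT)\le g-2$ for every top component $S$. By Lemma~\ref{lm:stab} no top component is a translate of an abelian subvariety. Proposition~\ref{prop:good} gives a unique defect $e$, and $\alpha-Y=Y$. Applying $-1$ proves (2).

\smallskip
\emph{We show that $\dim\TT\le2$.} Let $\TT_1\subset\TT$ be an irreducible fourfold. If $S+\TT_1$ had dimension $g-2$, its stabilizer would have dimension at least two by \eqref{eq:sum}, against Lemma~\ref{lm:stab}. So
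\begin{equation}\label{eq:rank}
T_a\TT_1\to T_0A/T_zY\ \text{ has rank at most one}
\end{equation}
for all smooth points $a\in\TT_1$ and $z\in Y$.

The term of codimension $n=g-4$ in \eqref{eq:zeta} is $\zeta_n=2(-\ell)^n/n!-\eta_n$. The value of $\eta_n$ on an $n$-plane $U$ is a non-zero multiple of $\int_Y|\phi|^2$, where $\phi$ is the holomorphic $n$-form with kernel $U^\perp$. So it vanishes exactly when $U^\perp$ meets all tangent spaces of $Y$.

If $\TT_1$ exists, choose a $2$-plane $\Pi\subset T_a\TT_1$, a smooth point $z_0\in Y$, and an $n$-plane $U$ with $T_{z_0}Y\cap\Pi^\perp\subset U\subset\Pi^\perp$. By \eqref{eq:rank}, $\Pi$ meets every $T_zY$, and $U$ meets every tangent space of every fourfold in $\TT$. So $\eta_n$ and $\zeta_n$ both vanish on $U$, which is impossible. Thus $\dim\TT\le3$ and $\zeta_n=0$, which proves (1). By (1), the sum of a threefold in $\TT$ with some top component would have dimension $g-1$. So $\dim\TT\le2$.

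\smallskip
\emph{Now let $\alpha=0$.} Let $G$ be the fiber of $e:I\to L^{-2}[3]$. The perfect complex $\Psi(G)$ has amplitude $[0,g-2]$ and support of codimension at least $g-2$. So its dual is a Cohen--Macaulay sheaf $\cT$ of dimension two. The fiber of $\cT$ at $a$ is $H^0(I\otimes L_a)^\vee$, which is non-zero for $a=0$. Hence the set of $a$ such that $\theta_a:=\theta(\cdot+a)$ vanishes on $Z$ is a surface.

Since $\dim\Supp\cT=2$, the class $\ch(G\otimes L)$ has no terms of codimension greater than two. It agrees with $e^\ell+e^{-\ell}$ in codimension at most three, so it equals $2+\ell^2$. Hence $\chi(G\otimes L^2)=2+g(g-1)$. As $\Psi$ is an equivalence and $\Psi(L^{-2})=L^2[-g]$, we also have
$$H^i(G\otimes L^2)=H^{-i}(\cT\otimes L^2)^\vee=0\qquad(i>0).$$
Let $\Omega$ be the kernel of $e:H^0(I\otimes L^2)\to H^3(\cO_A)$. The triangle $G\otimes L^2\to I\otimes L^2\to\cO_A[3]$ gives $\chi(G\otimes L^2)=1-g+\binom g2+\dim\Omega$. Therefore
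$$\dim\Omega=\tbinom{g+1}2+1.$$

We exhibit a basis. If $\theta_a$ vanishes on $Z$, then $\theta_a\theta_{-a}\in\Omega$, because $\Ext^3(L_{-a},\cO_A)=0$. In particular $\theta^2\in\Omega$, and $e$ factors through $I\otimes L^2/\theta L$. Multiplication by $\partial_v\theta$ maps $L|_\Theta$ to this quotient. Composing with $e$ gives a class $o(v)\in\Ext^3(L|_\Theta,\cO_A)=H^2(\cO_A)$. Up to a constant factor,
$$e(\theta\,\partial_v\partial_w\theta-\partial_v\theta\,\partial_w\theta)=o(v)\wedge w.$$
The left side is symmetric in $v$ and $w$. So $o(v)\wedge w\wedge v=0$ for all $w$, and hence $o(v)\wedge v=0$. By polarization the left side vanishes.

Thus $\Omega$ contains $\theta^2$ and all $\theta\,\partial_i\partial_j\theta-\partial_i\theta\,\partial_j\theta$. These sections are independent because the Gauss map is dominant, so they span $\Omega$. So $\theta_a\theta_{-a}$ lies in their span for all $a$ in a surface. By Riemann's addition formula, this says that the surface lies in the base locus of $\Gamma_{00}$, the system of sections of $2\Theta$ that vanish to order four at the origin. By \cite[Thm.~1]{GS}, an indecomposable ppav of dimension at least four on which this base locus has positive dimension is a Jacobian.
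\end{proof}

\subsection{The bielliptic loci}
Let $(P,L)$ have degree two. The group $K(L)\cong(\ZZ/2)^2$ acts on $|L|=\PP^1$. We call the six members with non-trivial isotropy \emph{special}. They are the pullbacks of the theta divisors of the three ppav $P/\langle k\rangle$, for $0\ne k\in K(L)$. We call $P$ \emph{primitive} if it has no non-zero abelian subvariety of degree one, and no proper one of degree two and dimension at least two. We need three lemmas.

\begin{lm}\label{lm:glue}
Let $P$ be primitive, of dimension at least five. Let $J=(P\times E)/K(L)$ be a ppav obtained by gluing an elliptic curve $E$ of degree two to $P$. Then $J$ is indecomposable, and has no abelian subvariety of degree two whose dimension and codimension are both at least two.
\end{lm}
\begin{proof}
Suppose $B$ and $B^\perp$ violate the claim. Neither lies in $P$, so $E$ has non-zero projections $E_1\subset B$ and $E_2\subset B^\perp$. Let $x,y$ be a basis of $H_1(E,\ZZ)$ with $\langle x,y\rangle=2$, and let $x_i,y_i$ be their projections. These lie in the dual lattices of $B$ and $B^\perp$. So the numbers $t_i=\langle x_i,y_i\rangle$ are positive, lie in $\frac12\ZZ$, and add up to $2$. Say $t_1\le1$.

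If $t_1=\frac12$, then $E_1$ has lattice $\langle2x_1,2y_1\rangle$, whose dual lies in the dual lattice of $B$. So $B=E_1\times B_1$, where $B_1\subset P$ is non-zero of degree one. If $t_1=1$, then $x_1,y_1,x_2,y_2$ span a unimodular lattice. The image of $\langle x_1,y_1\rangle$ in $K(L|_B)$ is isotropic, so $H_1(J,\ZZ)$ meets this lattice in a subgroup of index at most two. Then the surface $E_1+E_2\supset E$ has degree at most two, and so does its complement, which lies in $P$. Both cases contradict primitivity.
\end{proof}

\begin{lm}\label{lm:pencil}
Let $A$ satisfy $(*)$, let $E$ stabilize a top component, and put $P=E^\perp$. Let $Y\subset P$ be the union of the subvarieties of codimension four along which all members of the pencil are singular. Then a very general member has a unique defect, and it is non-zero on every component of $Y$.
\end{lm}
\begin{proof}
The components of $Y$ are stable. They have trivial stabilizer by Lemma~\ref{lm:stab}, so they are good by Proposition~\ref{prop:allgood}. The base locus has codimension two, so Proposition~\ref{prop:good}(2) applies. The twist $\alpha$ is torsion, so it is the same for all very general members. Hence $\alpha-Y=Y$, and the defect is non-zero on a component in each $K(L)$-orbit. Since $K(L)$ permutes the members of the pencil, it is non-zero on all components.
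\end{proof}

\begin{lm}\label{lm:vert}
Let $A$ satisfy $(*)$, and let $E$ be an elliptic curve of degree two. Suppose a non-zero $\beta\in E[2]$ preserves the union of the top components. Then every top component is $E$-invariant, or lies in a fiber of $\Theta\to A/E^\perp$ that is a special member.
\end{lm}
\begin{proof}
Write a general point of the component as $f+y$, with $f\in E$ and $y\in E^\perp$. The members $\theta(f+\cdot)$ and $\theta(f+\beta+\cdot)$ are both singular at $y$. If they are distinct, they span the pencil, and $E+y\subset\Sing\Theta$. If they coincide, they are special.
\end{proof}

\begin{prop}\label{prop:biell}
Let $P$ be primitive, of dimension $h\ge5$. If all members of $|L|$ are singular along a common subvariety of codimension four, then $P\in\cB_h$.
\end{prop}
\begin{proof}
The three ppav $P/\langle k\rangle$ are indecomposable, because $P$ is primitive. Suppose first that one of them is the Jacobian of a hyperelliptic curve $H$, and let $\varepsilon\in JH[2]$ define the cover $P$. Then $W_{h-3}\cap(W_{h-3}+\varepsilon)$ has dimension at least $h-4$. So the special linear system $|(h-3)g^1_2+\varepsilon|$ has dimension at least $h-4$. Hence $g^1_2+\varepsilon$ is effective, and $\varepsilon=w_1-w_2$ for two Weierstrass points.

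Identifying $w_1$ with $w_2$ gives an admissible double cover $C_0\to E_0$ of a nodal cubic. The Jacobian $JC_0$ is the extension of $JH$ by $\CC^*$ with class $\varepsilon$, and the norm to $JE_0=\CC^*$ is the square on this $\CC^*$. So the kernel of the norm is $P$. Smoothing the cover shows that $P\in\cB_h$.

We may thus assume, by \cite{MeP,HJ} and Corollary~\ref{cor:node}, that the special members are singular in codimension exactly four, with generic nodes. If some $J$ as in Lemma~\ref{lm:glue} is the Jacobian of a curve $C$, then $C\to J/P$ is a double cover and $P\in\cB_h$. Assume that none is. Then every such $J$ satisfies $(*)$, by Lemma~\ref{lm:glue} and \cite{MeP,HJ}. We derive a contradiction by choosing $E$ well.

\smallskip
\emph{The choice of $E$.} By Lemma~\ref{lm:pencil}, the defects of the general members form a rank one local system on an open subset of $|L|$. Its monodromy is that of $\LL$ at a general point $z\in Y$. This is the monodromy of the square root of the determinant of the transversal Hessian at $z$, a binary quartic on $|L|$. So there are at most four points of ramification, and none is a special member. By uniqueness of the defect these points form a $K(L)$-invariant set, which is therefore empty or a free orbit. Choose $E$ so that the double cover $E\to|L|$ given by \eqref{eq:theta} is branched at these points.

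Put $g=h+1$, and consider $\pi:J\to J/P$. The pure module $Q^{g-4}$ of Section~\ref{sec:hodge} now has a summand that is a rank one local system of finite order on all of $J/P$. After changing $\alpha$ by a torsion point of $E$, this summand is constant. Its $H^1$ is non-zero, so $H^{g-3}(\cW\otimes\CC_\alpha)\ne0$ by the decomposition theorem. Thus $J$ has a defect $e$, say with twist $\beta$.

\smallskip
\emph{All top components in $J$ are good.} Let $E'$ stabilize one of them. If $e$ were supported in fibers of $J\to J/E'^\perp$, then $\beta+E'$ would lie in $V^{g-3}$, against Lemmas~\ref{lm:stab} and~\ref{lm:amp}. So $e$ restricts to a defect on the general fiber. By Lemma~\ref{lm:pencil} it is non-zero on every $E'$-invariant top component, and so $\LL\cong\CC_\beta$ there. Proposition~\ref{prop:allgood} applies.

\smallskip
\emph{The contradiction.} By Proposition~\ref{prop:jac}, $\beta$ has order exactly two and preserves the union of the top components. If $\beta\in E$, then all top components are $E$-invariant by Lemma~\ref{lm:vert}, since the special members are singular only in codimension four. This contradicts Proposition~\ref{prop:jac}(1).

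If $\beta\notin E$, then $\cP_\beta$ defines a connected double cover $P'\to P$, of degree four. The sections on $P'$ are spanned by the restrictions of $\theta_f$ and $\theta_{f+\beta}$, for $f\in E$. All of these are singular along the preimage of $Y$. By Theorem~\ref{thm:base}, $P'$ has a non-zero abelian subvariety of degree one, or one of degree two and dimension at least two. Its image contradicts the primitivity of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We recall why the listed loci lie in $\cN_{g-4}$ \cite{AM,Deb88}. On $\cA^2_{t,g-t}$, formula \eqref{eq:theta} shows that $\Theta$ is singular along the sum of the two base loci. For a double cover $f:C\to E$ of genus $h+1$, the line bundles $f^*M(x_1+\dots+x_{h-4})$ with $\deg M=2$ form an $f^*E$-invariant subvariety of $\Sing\Theta_C$, of codimension four. So for $P\in\cB_h$ all members of $|L|$ are singular along a common subvariety of codimension four. This accounts for $\cE_{g,0}$ and $\cE_{g,1}$.

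Conversely, let $A\in\cN_{g-4}$. For $g=5$ we use \cite{Deb88,Don}, so let $g\ge6$. If $\dim\Sing\Theta>g-4$, then $A\in\cR_g\cup\cJ_g$ by \cite{EL,MeP,HJ}. So we may assume that $A$ satisfies $(*)$.

If a top component has a non-zero stabilizer, this is an elliptic curve $E$ of degree two, by Lemma~\ref{lm:stab}. Then $E^\perp$ is primitive, and Proposition~\ref{prop:biell} gives $A\in\cE_{g,1}$.

Otherwise all top components are good, by Proposition~\ref{prop:allgood}. Let $Y$ and $\alpha$ be as in Proposition~\ref{prop:jac}. If $\alpha=0$, then $A\in\cJ_g$. If $\alpha\ne0$, let $P\to A$ be the double cover defined by $\cP_\alpha$. Its pencil is spanned by $\theta$ and $\theta_\alpha$, which are both singular along the preimage of $Y$.

Suppose $P$ is not primitive. By $(*)$, the offending subvariety maps isomorphically onto $E^\perp$ for an elliptic curve $E\subset A$ of degree two. So $\alpha\in E$. By Lemma~\ref{lm:vert} every top component lies in a translate of $E^\perp$, against Proposition~\ref{prop:jac}(1). Hence $P$ is primitive, and Proposition~\ref{prop:biell} gives $A\in\cE_{g,0}$.
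\end{proof}

\begin{thebibliography}{dFEM04}

\bibitem[AM67]{AM}
A.~Andreotti and A.~Mayer.
\newblock On period relations for abelian integrals on algebraic curves.
\newblock {\em Ann. Scuola Norm. Sup. Pisa}, 21:189--238, 1967.

\bibitem[Bea77]{Bea}
A.~Beauville.
\newblock Prym varieties and the Schottky problem.
\newblock {\em Invent. Math.}, 41:149--196, 1977.

\bibitem[BL04]{BL}
C.~Birkenhake and H.~Lange.
\newblock {\em Complex abelian varieties}.
\newblock Springer, second edition, 2004.

\bibitem[Che26]{Che}
Y.~Chen.
\newblock Generic vanishing subschemes of codimension three.
\newblock arXiv:2609.15391, 2026.

\bibitem[Deb88]{Deb88}
O.~Debarre.
\newblock Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3.
\newblock {\em Duke Math. J.}, 57:221--273, 1988.

\bibitem[Deb99]{Deb99}
O.~Debarre.
\newblock {\em Tores et vari\'et\'es ab\'eliennes complexes}.
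\newblock Soci\'et\'e Math\'ematique de France, 1999.

\bibitem[DH07]{DH}
O.~Debarre and C.~Hacon.
\newblock Singularities of divisors of low degree on abelian varieties.
\newblock {\em Manuscripta Math.}, 122:217--228, 2007.

\bibitem[dFEM04]{dFEM}
T.~de~Fernex, L.~Ein, and M.~Musta\c t\u a.
\newblock Multiplicities and log canonical threshold.
\newblock {\em J. Algebraic Geom.}, 13:603--615, 2004.

\bibitem[Don88]{Don}
R.~Donagi.
\newblock The Schottky problem.
\newblock In {\em Theory of moduli}, volume 1337 of {\em Lecture Notes in Math.}, pages 84--137. Springer, 1988.

\bibitem[EL97]{EL}
L.~Ein and R.~Lazarsfeld.
\newblock Singularities of theta divisors and the birational geometry of irregular varieties.
\newblock {\em J. Amer. Math. Soc.}, 10:243--258, 1997.

\bibitem[GL91]{GL}
M.~Green and R.~Lazarsfeld.
\newblock Higher obstructions to deforming cohomology groups of line bundles.
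\newblock {\em J. Amer. Math. Soc.}, 4:87--103, 1991.

\bibitem[Gru10]{Gru}
S.~Grushevsky.
\newblock The Schottky problem.
\newblock arXiv:1009.0369, 2010.

\bibitem[GSM23]{GSM}
S.~Grushevsky and R.~Salvati~Manni.
\newblock Moduli of abelian varieties near the locus of products of elliptic curves.
\newblock arXiv preprint, 2023.

\bibitem[GS26]{GS}
S.~Grushevsky and A.~Shatsila.
\newblock The $\Gamma_{00}$ conjecture and hyperelliptic Jacobians.
\newblock arXiv:2612.06158, 2026.

\bibitem[HJ26]{HJ}
S.~Huang and Z.~Jiang.
\newblock GV-subschemes and hyperelliptic Jacobians.
\newblock arXiv:2611.15799, 2026.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld.
\newblock {\em Positivity in algebraic geometry. II}.
\newblock Springer, 2004.

\bibitem[MeP26]{MeP}
F.~Meng and M.~Popa.
\newblock Generic vanishing and singularities of theta divisors.
\newblock arXiv:2611.24361, 2026.

\bibitem[MuP19]{MuP}
M.~Musta\c t\u a and M.~Popa.
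\newblock Hodge ideals.
\newblock {\em Mem. Amer. Math. Soc.}, 262(1268), 2019.

\bibitem[Ola23]{Ola}
S.~Olano.
\newblock Weighted Hodge ideals of reduced divisors.
\newblock {\em Forum Math. Sigma}, 11, 2023.

\bibitem[Par25]{Par}
G.~Pareschi.
\newblock Singularities of base loci on abelian varieties.
\newblock arXiv:2512.18919, 2025.

\bibitem[PP08]{PP}
G.~Pareschi and M.~Popa.
\newblock Generic vanishing and minimal cohomology classes on abelian varieties.
\newblock {\em Math. Ann.}, 340:209--222, 2008.

\bibitem[Pod23]{Pod}
C.~Podelski.
\newblock The Gauss map for bielliptic Prym varieties.
\newblock arXiv:2311.13521, 2023.

\bibitem[PS13]{PS}
M.~Popa and C.~Schnell.
\newblock Generic vanishing theory via mixed Hodge modules.
\newblock {\em Forum Math. Sigma}, 1, 2013.

\bibitem[Sai90]{Sai90}
M.~Saito.
\newblock Mixed Hodge modules.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 26:221--333, 1990.

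\bibitem[Sai91]{Sai91}
M.~Saito.
\newblock On Koll\'ar's conjecture.
\newblock In {\em Several complex variables and complex geometry, Part 2}, volume~52 of {\em Proc. Sympos. Pure Math.}, pages 509--517. Amer. Math. Soc., 1991.

\bibitem[Sch15]{Schn}
C.~Schnell.
\newblock Torsion points on cohomology support loci: from $\mathcal D$-modules to Simpson's theorem.
\newblock In {\em Recent advances in algebraic geometry}, pages 405--421. Cambridge Univ. Press, 2015.

\bibitem[Sch17]{Schr}
S.~Schreieder.
\newblock Decomposable theta divisors and generic vanishing.
\newblock {\em Int. Math. Res. Not. IMRN}, 2017. arXiv:1602.06226.

\end{thebibliography}

\end{document}
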